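# The sharp Hölder regularity for $L^p$-boundedness of wave operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=(-\Delta)^m+V$ on $\mathbb R^n$, where $m\ge1$ and $n\ge 4m-1$. For every $1\le p\le\infty$ we determine how much Hölder regularity of $V$ is needed for the wave operators to be bounded on $L^p$. The threshold is $(n-1)|\frac12-\frac1p|-(2m-1)$, and we decide all endpoint cases. As a consequence, the $L^1\to L^\infty$ dispersive estimate for $-\Delta+V$ holds in every dimension down to the Goldberg–Visan exponent $(n-3)/2$.

## 1. Introduction

Let $H_0=(-\Delta)^m$, let $H=H_0+V$ with $V$ real, and let $W_\pm=\operatorname{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0}$. Since $f(H)P_{ac}=W_\pm f(H_0)W_\pm^*$, bounds for $W_\pm$ on $L^p$ transfer estimates from $H_0$ to $H$. Throughout, $n\ge4m-1$ and
$$\kappa=2m-1,\qquad \theta=\Big|\frac12-\frac1p\Big|,\qquad s_p=(n-1)\theta-\kappa,\qquad s_*=s_1=s_\infty=\frac{n+1}2-2m .$$

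Put $\|U\|_*=\|\langle x\rangle^{n+4}U\|_\infty$. Let $\alpha=k+\nu$ with $k\in\mathbb N_0$ and $0\le\nu<1$. We write $V\in\mathcal C^\alpha$ if $\|\partial^\gamma V\|_*<\infty$ for $|\gamma|\le k$, and $\|\partial^\gamma V(\cdot+h)-\partial^\gamma V\|_*\lesssim|h|^\nu$ for $|\gamma|=k$, $|h|\le1$. Derivatives are weak, so $\mathcal C^0$ requires only decay.

Let $K=\lfloor n/2\rfloor+1$ and $\|f\|_{L^{2,s}}=\|\langle x\rangle^sf\|_2$. We make the usual spectral assumption.

**(S)** $H$ has no positive eigenvalue, and zero is regular, that is, $I+H_0^{-1}V$ is injective on $L^{2,-K-1}$.

For $m=1$ the first condition is automatic.

### Previous results

*Sufficient conditions.* For $m=1$, Yajima [Y1, Y2] and Finco–Yajima [FY] proved $L^p$-boundedness assuming decay, (S), and $\mathcal F(\langle x\rangle^{2\sigma}V)\in L^{(n-1)/(n-2)}$ for some $\sigma>\frac{n-2}{n-1}$. This remains the high-energy hypothesis in recent work [CMY]. Erdoğan and Green [EG2, EG3] obtained analogues for $m\ge2$. These conditions hold when $V$ has more than $\frac n{n-1}s_*$ derivatives. I know of no smaller sufficient exponent for any $p\ne2$.

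*Counterexamples.* For $m=1$, Goldberg and Visan [GV] showed that the dispersive estimate can fail for compactly supported $V\in C^\alpha$ with $\alpha<\frac{n-3}2$. Erdoğan, Goldberg and Green [EGG] showed that $W_\pm$ can be unbounded on $L^p$ when $0\le\alpha<s_*-n/p$. They expected that the known sufficient condition is not sharp, and that the smoothness assumed when $n=4m-1$ is unnecessary.

### New results

**Theorem 1.** Let $\alpha\ge0$, and let $V\in\mathcal C^\alpha$ be real and satisfy (S).

(a) If $1<p<\infty$ and $\alpha\ge s_p$, then $W_\pm$ are bounded on $L^p$.

(b) If $\alpha>s_*-\frac12$ and $\langle x\rangle V\in H^{s_*}$, then $W_\pm$ are bounded on $L^p$ for all $1\le p\le\infty$. This applies if $\alpha>s_*$, and also if $n$ is odd and $\alpha=s_*$.

**Theorem 2.** For every $\alpha\ge0$ there is a real, compactly supported $V\in C^\alpha$, of arbitrarily small norm and satisfying (S), such that $W_\pm$ are unbounded on $L^p$ whenever $s_p>\alpha$. If $n$ is even and $\alpha=s_*$, they are unbounded on $L^1$ and on $L^\infty$.

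Thus $W_\pm$ are bounded on $L^p$ for all real $V\in\mathcal C^\alpha$ satisfying (S) **if and only if** $\alpha\ge s_p$, with strict inequality required exactly when $n$ is even and $p\in\{1,\infty\}$.

For $2<p<\infty$ we have $s_p=s_*-(n-1)/p$, so the necessary condition of [EGG] is also not sharp. For $m=1$, $n\ge4$ and merely bounded decaying potentials, the exact range is $\frac{2(n-1)}{n+1}\le p\le\frac{2(n-1)}{n-3}$. For $n=4m-1$ no smoothness is needed.

The intertwining identity gives the following.

**Corollary 3.** Let $m=1$, and let $V\in\mathcal C^\alpha$ be real and satisfy (S). Suppose that $\alpha\ge\frac{n-3}2$ if $n$ is odd, and $\alpha>\frac{n-3}2$ if $n$ is even. Then $\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}$.

Above dimension three, this threshold had been reached for $n=4,5$ [CCV1] and $n=5,7$ [EG1]. It was conjectured for all $n$ in [CCV2], with less decay than is assumed here. I have not optimized the decay rate.

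### Method

The main idea is taken from Cardoso, Cuevas and Vodev [CCV2]. At frequency $N$, they mollify $V$ at an $N$-dependent scale and control the rough remainder by weighted $L^2$ estimates. They treat the smooth part by the Fourier representation of Journé–Soffer–Sogge [JSS] for short times, and by local decay for long times.

We apply this to wave operators at every mollification scale $M\le N$. The short-time representation is used only to locate the kernel: a potential of frequency $M$ deflects a wave of frequency $N$ by an angle $O(M/N)$. Within that angle we use an $L^2$ bound. As a result, the part of $W_\pm$ that is nonlinear in $V$ needs almost half a derivative less than the linear part. Both theorems then reduce to the first Born term.

## 2. Preliminaries

Since $W_+f=\overline{W_-\bar f}$, we consider only $W=W_-$. Write $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$ and $e_\eta(x)=e^{ix\cdot\eta}$. For $X$ bounded on $L^2$, $\|X\|_{p\to p}$ is the best constant in $\|Xf\|_p\le C\|f\|_p$ for $f\in L^2\cap L^p$. We use repeatedly that
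$$K>n/2,\qquad 2K+2\le n+4 .$$
The letters $M,N$ denote dyadic numbers $\ge1$, and $L$ is an arbitrarily large exponent.

Frequency cutoffs are smooth, real and radial. Let $\Phi=1$ on $|\xi|\le1$, with support in $|\xi|\le2$, and put $\psi=\Phi-\Phi(2\,\cdot)$. Let $\tilde\psi=1$ on $\frac14\le|\xi|\le4$, with support in $\frac18\le|\xi|\le8$. Set
$$P_{\le N}=\Phi(D/N),\qquad P_N=\psi(D/N),\qquad \tilde P_N=\tilde\psi(D/N).$$
Put $V_{\le M}=P_{\le M}V$, $V_1=V_{\le1}$, and $V_M=P_MV$ for $M\ge2$. For $V\in\mathcal C^\alpha$, Taylor's formula gives
$$\|V_{\le M}\|_*\lesssim1,\qquad \|V_M\|_*+\|V-V_{\le M}\|_*\lesssim M^{-\alpha}.\tag{2.1}$$

### Resolvents

Let $R(\lambda)=(H_0-\lambda^{2m}-i0)^{-1}$. We use the following standard facts [A, FSWY, EG3, EGG]. The convolution kernel of $R(\lambda)$ is $|z|^{2m-n}\mathcal G(\lambda|z|)$, where $\mathcal G$ is continuous on $[0,\infty)$ and
$$|\mathcal G^{(k)}(r)|\lesssim r^{\min(0,1-k)}\quad(r\le1),\qquad |\mathcal G^{(k)}(r)|\lesssim r^{s_*}\quad(r\ge1),\tag{2.2}$$
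$$\mathcal G(r)=c\,e^{ir}r^{s_*}\big(1+O(1/r)\big)\quad(r\to\infty),\qquad c\ne0.\tag{2.3}$$
Moreover,
$$\|\partial_\lambda^kR(\lambda)\|_{L^{2,k+1}\to L^{2,-k-1}}\lesssim\lambda^{-\kappa}\qquad(\lambda\ge1).\tag{2.4}$$
For $\lambda>0$, the operator $R(\lambda)V$ is compact on $L^{2,-K-1}$, and $I+R(\lambda)V$ is invertible there exactly when $\lambda^{2m}$ is not an eigenvalue of $H$. We put $R_V=(I+RV)^{-1}R$.

Let $w_k(\lambda)=1+\lambda^{\min(0,1-k)}$. For a family of operators $T(\lambda)$, set
$$[T]_k=\|\partial_\lambda^kT\|_{L^{2,k-2K}\to L^{2,K}}+\|\partial_\lambda^kT^*\|_{L^{2,k-2K}\to L^{2,K}} .$$

**Lemma 2.1.** Let $j\ge2$ and $T=U_1RU_2\cdots RU_j$. Under (S), any factor $R$ may be replaced by $R_V$. Then
$$[T]_k\lesssim w_k(\lambda)\langle\lambda\rangle^{-(j-1)\kappa}\prod_l\|U_l\|_*\qquad(0\le k\le K).$$

*Proof.* We first show that
$$\|\partial_\lambda^kR\|_{L^{2,k+1}\to L^{2,-K-1}}\lesssim w_k(\lambda)\langle\lambda\rangle^{-\kappa}\qquad(0\le k\le K).\tag{2.5}$$
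For $\lambda\ge1$ this follows from (2.4). For $\lambda\le1$, (2.2) and $s_*\ge0$ bound the kernel by a constant times
$$w_k(\lambda)\big(|z|^{2m-n}1_{|z|\le1}+\langle z\rangle^{k-(n-1)/2}\big).$$
The first term is integrable and compactly supported. The second gives a Hilbert–Schmidt operator between the stated spaces, because $\int\langle x\rangle^{-2K-2}\langle x-y\rangle^{2k-n+1}dx\lesssim\langle y\rangle^{2k-n+1}$.

Hence $RV$ is a norm-continuous family of compact operators for $\lambda\in[0,\infty)$, and it tends to zero at infinity. By (S), $(I+RV)^{-1}$ is uniformly bounded on $L^{2,-K-1}$. Differentiating the inverse gives (2.5) for $R_V$. The adjoints $R^*,R_V^*$ are the complex conjugates of $R,R_V$, so they satisfy (2.5) too.

Now apply the Leibniz rule. The rightmost potential maps $L^{2,k-2K}$ into $L^{2,k+2}$, and each of the others maps $L^{2,-K-1}$ into $L^{2,K+1}$. ∎

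### The stationary formula

Let $\mathcal D=\{f:\hat f\in C_c^\infty(\mathbb R^n\setminus0)\}$. Operator identities are first understood as identities of forms on $\mathcal D$. We say that $X$ has *Fourier kernel* $k$ if $\widehat{Xf}(\xi)=(2\pi)^{-n}\int k(\xi,\eta)\hat f(\eta)\,d\eta$.

With $E(\lambda)=\delta(|D|-\lambda)$, define
$$\Omega_\mu[T]=\int_0^\infty(|D|^\mu-\lambda^\mu-i0)^{-1}\,T(\lambda)E(\lambda)\,d\lambda,\qquad \Omega=\Omega_{2m}.$$
Its Fourier kernel is
$$\frac{\mathcal F[T(|\eta|)e_\eta](\xi)}{|\xi|^\mu-|\eta|^\mu-i0}.$$
The stationary representation of the wave operator [A, EG2] reads
$$W=I-\Omega[T_V],\qquad VW=\int_0^\infty T_V(\lambda)E(\lambda)\,d\lambda,\qquad T_V=V-VR_VV.\tag{2.6}$$

### Multiplying Fourier kernels

Suppose that $b(\xi,\eta)=\int e^{-i(u\cdot\xi+v\cdot\eta)}d\nu(u,v)$ for a finite measure $\nu$, and put $\|b\|_{\mathcal M}=\|\nu\|$. Define
$$b\circ X=\int e^{-iu\cdot D}Xe^{-iv\cdot D}\,d\nu(u,v).$$
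This multiplies the Fourier kernel of $X$ by $b$. For the kernels above, one checks this by replacing $i0$ with $i\varepsilon$ and using dominated convergence. Clearly $\|b\circ X\|_{p\to p}\le\|b\|_{\mathcal M}\|X\|_{p\to p}$.

Let $\chi_1,\chi_2$ be compactly supported cutoffs with $\chi_1=1$ near $\operatorname{supp}\chi_2$. For $\mu\in\{2,2m\}$,
$$\left\|\frac{(1-\chi_1(\xi/N))\,\chi_2(\eta/N)}{|\xi|^\mu-|\eta|^\mu}\right\|_{\mathcal M}\lesssim N^{-\mu}.\tag{2.7}$$
Indeed, after scaling to $N=1$, the dyadic piece $\langle\xi\rangle\sim2^l$ has norm $O(2^{-l\mu})$.

## 3. An estimate on balls

**Lemma 3.1.** Let $\phi_1,\phi_2\in C_c^\infty(\mathbb R^n\setminus0)$ be cutoffs, let $\mu\ge1$, and let $X=\phi_1(D/N)\,\Omega_\mu[T]\,\phi_2(D/N)$. Suprema below are over $\lambda/N\in\operatorname{supp}\phi_2$.

(a) $\|X\|_{2\to2}\lesssim N^{1-\mu}\sup\|T(\lambda)\|_{L^{2,-1}\to L^{2,1}}$.

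(b) Suppose that $\sup[T]_k\le A$ for $0\le k\le K$. For $Y\in\{X,X^*\}$, every $y$, and every ball $B$ of radius $r\in(0,\infty]$,
$$\|Y\delta_y\|_{L^1(B)}\lesssim A\,N^{1-\mu+n/2}\min\big(1,r/\langle y\rangle\big)^{(n-1)/2}.$$

*Proof.* **Reduction to the half-wave group.** Choose a cutoff $\chi\in C_c^\infty(\mathbb R^n\setminus0)$ equal to $1$ on both supports. Put $S(\lambda)=1_{\lambda>0}\,\phi_2(\lambda/N)T(\lambda)$ and $\Gamma=\chi(D/N)\Omega_1[S]\chi(D/N)$. Then
$$X=N^{1-\mu}\,b(\cdot/N)\circ\Gamma,\qquad b=\phi_1(\xi)\chi(\eta)\frac{|\xi|-|\eta|}{|\xi|^\mu-|\eta|^\mu}\in C_c^\infty .$$
This is an average of translations by $u/N$ and $v/N$ with a Schwartz weight. The centre of $B$ is arbitrary, and $\langle y\pm v/N\rangle^{-1}\lesssim\langle v\rangle\langle y\rangle^{-1}$. So it suffices to prove the estimates for $\Gamma$, with $\mu=1$.

Let $\mathcal E_t=e^{-it|D|}\chi(D/N)$. Write the resolvent of $|D|$ and $E(\lambda)$ as time integrals. Then both $\Gamma$ and $\Gamma^*$ take the form
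$$Yf=c\int_{J_1}\mathcal E_t\check F(t)\,dt,\qquad F(\lambda)=S^\#(\lambda)\int_{J_2}e^{is\lambda}\mathcal E_sf\,ds,\tag{3.1}$$
where $\check F(t)=\int e^{it\lambda}F(\lambda)\,d\lambda$. The triple $(J_1,J_2,S^\#)$ is $(\mathbb R_+,\mathbb R,S)$ for $\Gamma$ and $(\mathbb R,\mathbb R_-,S^*)$ for $\Gamma^*$.

The trace lemma gives the Kato smoothing bound $\|\mathcal E_tf\|_{L^2_tL^{2,-1}}\lesssim\|f\|_2$, uniformly in $N$. This bound, its dual, and Plancherel's theorem in $t$ prove (a).

For (b) we use the standard kernel estimate
$$|\mathcal E_t(z)|\lesssim N^n\langle Nz\rangle^{-(n-1)/2}\big\langle N(|z|-|t|)\big\rangle^{-L}.\tag{3.2}$$

**The outer factor.** We claim that
$$\|\mathcal E_tg\|_{L^1(B)}\lesssim\min(r,\langle t\rangle)^{(n-1)/2}\|g\|_{L^{2,K}}.\tag{3.3}$$
First let $g$ be supported in a unit cube with centre $x_0$. For $l\in\mathbb N_0$, put $\Sigma_l=\{x:l\le||x-x_0|-|t||<l+1\}$. Then
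$$|\Sigma_l\cap B|\lesssim\min(r,\langle t\rangle+l)^{n-1},\qquad \|\mathcal E_tg\|_{L^2(\Sigma_l)}\lesssim\langle l\rangle^{-L}\|g\|_2 .$$
The second bound follows from $L^2$-boundedness for $l\le2\sqrt n$, and from (3.2) for larger $l$. Apply Cauchy–Schwarz on each $\Sigma_l\cap B$ and sum in $l$. For general $g$, sum over unit cubes $Q$, using $\sum_Q\|g\|_{L^2(Q)}\lesssim\|g\|_{L^{2,K}}$.

**The inner factor.** For $f=\delta_y$, the inner integral in (3.1) equals $\sum_\pm e^{\pm i\lambda|y|}g_\pm$, where
$$g_\pm(\lambda,x)=\int_{J_2\cap\mathbb R_\pm}e^{i(s\mp|y|)\lambda}\mathcal E_s(x-y)\,ds .$$
Since $||s|-|y||\le||s|-|x-y||+|x|$, (3.2) gives
$$|\partial_\lambda^lg_\pm|\lesssim N^{(n-1)/2}\langle x\rangle^l|x-y|^{-(n-1)/2}.$$
Hence $\|\partial_\lambda^lg_\pm\|_{L^{2,-K-l}}\lesssim(N/\langle y\rangle)^{(n-1)/2}$.

Put $F_\pm=S^\#g_\pm$. Its $\lambda$-support has length $O(N)$, and $L^{2,-K-l}\subset L^{2,k-2K}$ when $k+l\le K$. Therefore
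$$\|F_\pm\|_{H^K(\mathbb R;L^{2,K})}\lesssim AN^{n/2}\langle y\rangle^{-(n-1)/2}.$$

Now $\check F(t)=\sum_\pm\check F_\pm(t\pm|y|)$, and $\min(r,\langle t\rangle)\lesssim\min(r,\langle y\rangle)\langle t\pm|y|\rangle$. By (3.3),
$$\|Y\delta_y\|_{L^1(B)}\lesssim\min(r,\langle y\rangle)^{(n-1)/2}\sum_\pm\int\langle s\rangle^{(n-1)/2}\|\check F_\pm(s)\|_{L^{2,K}}\,ds .$$
Since $K>n/2$, the last integral is $\lesssim\|F_\pm\|_{H^K(\mathbb R;L^{2,K})}$. ∎

## 4. The higher Born terms

Fix $j\ge2$. Let $\|U_l\|_*\le1$, and put
$$X=X(U_1,\dots,U_j)=\tilde P_N\,\Omega[U_1RU_2\cdots RU_j]\,P_N .$$
Lemmas 2.1 and 3.1 (with $r=\infty$), followed by interpolation, give
$$\|X\|_{p\to p}\lesssim N^{-j\kappa}N^{n\theta}.\tag{4.1}$$
The same holds if a factor $R$ is replaced by $R_V$. For mollified potentials there is a better bound.

**Proposition 4.1.** Suppose that $1\le M\le N/(8j)$ and that each $\hat U_l$ is supported in $|k|\le2M$. Then, for $1\le p\le\infty$,
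$$\|X\|_{p\to p}\lesssim N^{-j\kappa}(NM^{n-1})^\theta .$$

*Proof.* By interpolation with the case $p=2$ of (4.1), it suffices to show that
$$\|Y\delta_y\|_1\lesssim N^{-j\kappa}N^{1/2}M^{(n-1)/2},\qquad Y\in\{X,X^*\},\tag{4.2}$$
uniformly in $y$.

**Step 1: local decay and the Dyson formula.** Write $\tau=N^\kappa|t|$. By stationary phase, the kernel of $e^{itH_0}\tilde P_N$ is $O(N^n(N\tau)^{-n/2})$. By nonstationary phase, it is $O(N^n(N\tau)^{-L})$ on $|z|\le c\tau$. Splitting the weights at $|x|=c\tau/2$ and using $L^2$-boundedness, we obtain
$$\|e^{itH_0}\tilde P_N\|_{L^{2,K+1}\to L^{2,-K-1}}\lesssim\langle\tau\rangle^{-K-1},\tag{4.3}$$
$$\|e^{itH_0}\tilde P_N\delta_y\|_{L^{2,-K-1}}\lesssim N^{n/2}d_y(\tau),\qquad d_y(\tau)=\begin{cases}\langle\tau\rangle^{-n/2},&\tau\le C\langle y\rangle,\\ \tau^{-K-1},&\tau>C\langle y\rangle.\end{cases}\tag{4.4}$$
The same bounds hold with $P_N$. Since $n\ge3$, we have $\int_0^\infty d_y\lesssim1$.

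The potentials change frequencies by at most $2jM\le N/4$ in total. So $\tilde P_N$ may be inserted next to each resolvent in $X$. By (4.3), the formula
$$\tilde P_NR(\lambda)=i\int_0^\infty e^{is\lambda^{2m}}e^{-isH_0}\tilde P_N\,ds$$
converges absolutely between the weighted spaces. With $U(t)=e^{-itH_0}Ue^{itH_0}$, it yields
$$X=i^j\int_{0<t_1<\dots<t_j}U_1(t_1)\cdots U_j(t_j)P_N\,dt .$$
Here too $\tilde P_N$ may be inserted to the left of each factor.

Fix $y$. For $a\in\mathbb N_0$ put
$$\tau_a=2^aC_1\langle y\rangle,\qquad r_a=C_0\tau_aM/N,$$
where $C_0,C_1$ are large constants. Let $X_0$ be the part of the integral with $N^\kappa t_j\le\tau_0$. For $a\ge1$, let $X_a$ be the part with $\tau_{a-1}<N^\kappa t_j\le\tau_a$. Write $Y_a=X_a$ or $X_a^*$, according to the choice of $Y$.

**Step 2: localization.** We use the identity of [JSS],
$$U(t)=(2\pi)^{-n}\int\hat U(k)\,e^{ik\cdot x}e^{-it(|D+k|^{2m}-|D|^{2m})}\,dk .$$
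It expresses $U_1(t_1)\cdots U_j(t_j)P_N$ as a superposition of operators $e^{ik_{(1)}\cdot x}e^{-i\varphi(D)}P_N$, with total mass at most $\prod\|\hat U_l\|_1\lesssim M^{jn}$. Here $k_{(l)}=k_l+\dots+k_j$, $k_{(j+1)}=0$, and
$$\varphi(\eta)=\sum_lt_l\big(|\eta+k_{(l)}|^{2m}-|\eta+k_{(l+1)}|^{2m}\big).$$

If $N^\kappa t_j\le\tau_a$, every derivative of $\zeta\mapsto\varphi(N\zeta)$ is $O(\tau_aM)$ on $\operatorname{supp}\psi$. For large $C_0$, nonstationary phase therefore bounds the kernel of $e^{-i\varphi(D)}P_N$ by $O(N^n(N|z|)^{-L})$ on $|z|\ge r_a$. This bound depends only on $|z|$, so it also applies to the adjoint. Integrating in $z$, $k$ and $t$, and taking $L$ large, we get
$$\|Y_a\delta_y\|_{L^1(|x-y|>r_a)}\lesssim(\tau_aN^{-\kappa})^jM^{jn}(\tau_aM)^{n-L}\lesssim N^{-j\kappa}\tau_a^{-1}.\tag{4.5}$$

**Step 3: long times.** Let $a\ge1$. Put $u_l=N^\kappa(t_l-t_{l-1})$ for $l\ge2$. Put $u_1=N^\kappa t_j$ if $Y=X$, and $u_1=N^\kappa t_1$ if $Y=X^*$. By (4.3) and (4.4), the integrand of $Y_a\delta_y$ has $L^2$ norm
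$$\lesssim N^{n/2}d_y(u_1)\prod_{l\ge2}\langle u_l\rangle^{-K-1}.$$
On the domain of integration some $u_l$ is at least $\tau_a/(2j)$, which exceeds $C\langle y\rangle$ if $C_1$ is large. Thus $\|Y_a\delta_y\|_2\lesssim N^{n/2-j\kappa}\tau_a^{-K}$. By Cauchy–Schwarz,
$$\|Y_a\delta_y\|_{L^1(|x-y|\le r_a)}\lesssim N^{-j\kappa}M^{n/2}\tau_a^{n/2-K}.\tag{4.6}$$

**Step 4: summation.** Sum (4.5) over $a\ge0$ and (4.6) over $a\ge1$. This gives
$$\|Y\delta_y\|_{L^1(|x-y|>r_0)}\lesssim N^{-j\kappa}M^{n/2}.$$
On the remaining ball, $r_0/\langle y\rangle\sim M/N$. Lemmas 2.1 and 3.1(b) then give
$$\|Y\delta_y\|_{L^1(|x-y|\le r_0)}\lesssim N^{-j\kappa+n/2}(M/N)^{(n-1)/2}.$$
Since $M\le N$, these two bounds prove (4.2). ∎

**Proposition 4.2.** Let $V\in\mathcal C^\alpha$ satisfy (S), let $1\le p\le\infty$, and let $\alpha>s_p-\frac12$. Then there is $\varepsilon>0$ such that
$$\|\tilde P_N\,\Omega[T_V-V]\,P_N\|_{p\to p}\lesssim N^{-\varepsilon}.$$

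*Proof.* Choose $\varepsilon\in(0,\frac12]$ with $\alpha\ge s_p-\frac12+\varepsilon$. Expand
$$T_V-V=\sum_{j=2}^{n-1}(-VR)^{j-1}V-(-VR)^{n-2}VR_VV .$$
By (4.1), the last term contributes $O(N^{n/2-n\kappa})=O(N^{-n/2})$.

Fix $2\le j<n$. By (4.1) we may assume $N\ge8j$. Let $M_0$ be the largest dyadic number not exceeding $N/(8j)$. Writing $X(U)=X(U,\dots,U)$, we have
$$X(V)=X(V_{\le1})+\sum_{2\le M\le M_0}\big(X(V_{\le M})-X(V_{\le M/2})\big)+\big(X(V)-X(V_{\le M_0})\big).$$
By multilinearity, each difference is a sum of $j$ terms, each with an entry $V_M$ or $V-V_{\le M_0}$. Apply (4.1) to the last difference and Proposition 4.1 to everything else. By (2.1),
$$\|X(V)\|_{p\to p}\lesssim N^{\theta-j\kappa}\sum_{M\le N}M^{(n-1)\theta-\alpha}\lesssim N^{\theta-2\kappa}N^{\kappa+1/2-\varepsilon}\le N^{-\varepsilon}.$$
The last step uses $\theta\le\frac12$ and $\kappa\ge1$. ∎

## 5. The first Born term

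Put
$$\|U\|_\sharp=\big\|\langle\xi\rangle^{(n-3)/2}(|\hat U|+|\nabla\hat U|)\big\|_2\sim\|\langle x\rangle U\|_{H^{(n-3)/2}}.$$
If $\hat U$ is supported in $|k|\le2M$, then
$$\|U\|_\sharp\lesssim M^{(n-3)/2}\|U\|_*.\tag{5.1}$$
The following formula is due to Yajima [Y1].

**Lemma 5.1.** Let $\|U\|_*+\|U\|_\sharp<\infty$, and put
$$\mathcal L_U(t,\omega)=\frac{i}{2(2\pi)^n}\int_0^\infty e^{irt}r^{n-2}\hat U(r\omega)\,dr .$$
Then $\|\langle t\rangle\mathcal L_U\|_{L^2(\mathbb R\times S^{n-1})}\lesssim\|U\|_\sharp$. The integral kernel of $\Omega_2[U]$ is
$$\rho^{1-n}\mathcal L_U(t,\omega),\qquad x-y=\rho\omega,\quad t=y\cdot\omega+\frac\rho2=\frac{|x|^2-|y|^2}{2\rho}.\tag{5.2}$$
In particular, $\|\Omega_2[U]\|_{p\to p}\le2\|\mathcal L_U\|_1\lesssim\|U\|_\sharp$ for $1\le p\le\infty$.

*Proof.* The first bound follows from Plancherel's theorem in $t$. Hardy's inequality handles the term in which $\partial_r$ falls on $r^{n-2}$.

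In the Fourier kernel put $\xi=\eta+r\omega$, and use
$$\frac1{|\xi|^2-|\eta|^2-i0}=\frac i{2r}\int_0^\infty e^{-i\rho(r/2+\omega\cdot\eta)}d\rho .$$
This gives
$$\Omega_2[U]f(x)=\int_{S^{n-1}}\int_0^\infty\mathcal L_U(x\cdot\omega-\rho/2,\omega)f(x-\rho\omega)\,d\rho\,d\omega,$$
first for compactly supported $\hat U$ and then by approximation. This is (5.2). The last claim is Schur's test. ∎

The endpoint cases rest on the next lemma.

**Lemma 5.2.** Let $\phi\in C_c^\infty(\mathbb R^n\setminus0)$. For every finite family $(U_N)_{N\ge1}$ as in Lemma 5.1,
$$\sup_y\Big\|\sum_N\phi(D/N)\,\Omega_2[U_N]\delta_y\Big\|_1\lesssim\Big(\sum_N\|U_N\|_\sharp^2\Big)^{1/2}.$$

*Proof.* Put $g_N=\Omega_2[U_N]\delta_y$ and $g=(\sum|g_N|^2)^{1/2}$. Fix $1<u<\frac n{n-1}$, and define $q\in(1,2)$ by $\frac1q=\frac12+\frac1{2u}$. For each cube $Q$ of the unit lattice,
$$\Big\|\sum_N\phi(D/N)(1_Qg_N)\Big\|_1\lesssim\|g\|_{L^q(Q)} .$$
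On $3Q$ this follows from Hölder's inequality and the Littlewood–Paley inequality in $L^q$. Outside $3Q$ it holds because the kernel of $\phi(D/N)$ has $L^1(|z|\ge1)$ norm $O(N^{-1})$.

With $\rho,t$ as in (5.2), let $w(x)=\rho^{1-n}\langle t\rangle^{-2}$. Polar coordinates about $y$ give $\int g^2w^{-1}dx\lesssim\sum\|U_N\|_\sharp^2$. By Hölder and Cauchy–Schwarz,
$$\sum_Q\|g\|_{L^q(Q)}\le\Big(\int g^2w^{-1}\Big)^{1/2}\Big(\sum_Q\|w\|_{L^u(Q)}\Big)^{1/2}.$$
It remains to bound the last sum uniformly in $y$.

The cubes on which $\rho\lesssim1$ contribute $O(1)$, since $\rho^{1-n}\in L^u_{loc}$. Where $\rho\ge4\langle y\rangle$ we have $t\ge\rho/4$, so $w\lesssim\rho^{-n-1}$. These cubes also contribute $O(1)$.

Consider the cubes on which $\rho\sim\varrho$, where $\varrho$ is dyadic and $1\lesssim\varrho\lesssim\langle y\rangle$. Put $\delta=\varrho/\langle y\rangle$. On these cubes $|x|+|y|\gtrsim\langle y\rangle$, so $|t|\gtrsim||x|-|y||/\delta$. If the distance from $Q$ to the sphere $\{|x|=|y|\}$ lies in $[l,l+1)$, it follows that
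$$\|w\|_{L^u(Q)}\lesssim\varrho^{1-n}\delta^{1/u}\langle l\rangle^{-2}.$$
For each $l$ there are $O(\varrho^{n-1})$ such cubes. The total over all $l$ is $O((\varrho/\langle y\rangle)^{1/u})$, and the sum over dyadic $\varrho\lesssim\langle y\rangle$ is $O(1)$. ∎

Define
$$\mathcal B=\Omega[V](I-P_{\le1}),\qquad \mathcal B_N=\tilde P_N\Omega[V]P_N .$$
By Lemma 3.1(a), the series $\sum_{N\ge2}\mathcal B_N$ converges in norm on $L^2$. By (2.7), $\|(I-\tilde P_N)\Omega[V]P_N\|_{p\to p}\lesssim N^{-2m}$. Hence
$$\mathcal B-\sum_{N\ge2}\mathcal B_N\quad\text{is bounded on every }L^p .\tag{5.3}$$

As in [EG2], we factor $|\xi|^{2m}-|\eta|^{2m}=(|\xi|^2-|\eta|^2)\,\Pi(\xi,\eta)$. The polynomial $\Pi$ is homogeneous of degree $2m-2$ and positive away from the origin. Put $\phi=\tilde\psi/(m|\xi|^{2m-2})$ and
$$\mathcal B_N'=N^{2-2m}\phi(D/N)\,\Omega_2[V]\,\psi(D/N)=\sum_{M\le16N}N^{2-2m}\phi(D/N)\,\Omega_2[V_M]\,\psi(D/N).\tag{5.4}$$
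The function $\big(\Pi(\xi,\eta)^{-1}-\Pi(\xi,\xi)^{-1}\big)/(|\xi|^2-|\eta|^2)$ is smooth for $\xi\ne0$ and homogeneous of degree $-2m$. Thus $\mathcal B_N-\mathcal B_N'=b\circ V$ with $\|b\|_{\mathcal M}\lesssim N^{-2m}$, and
$$\|\mathcal B_N-\mathcal B_N'\|_{p\to p}\lesssim N^{-2m}.\tag{5.5}$$

By Lemma 5.1 and (5.1), the $M$-th term in (5.4) has norm $O(M^{s_*-\alpha})$ on $L^1$ and $L^\infty$. By Lemma 3.1(a), it has norm $O(M^{-\kappa-\alpha})$ on $L^2$. Its norm on $L^p$ is therefore $O(M^{s_p-\alpha})$, which gives
$$\|\mathcal B_N\|_{p\to p}\lesssim N^{1/2}\qquad\text{if }\alpha>s_p-\tfrac12.\tag{5.6}$$

**Proposition 5.3.** Under the hypotheses of Theorem 1(a) or 1(b), $\mathcal B$ is bounded on the corresponding $L^p$.

*Proof.* In case (b) with $m=1$, this follows from Lemma 5.1. In the other cases, by (5.3) and (5.5), it suffices to bound finite sums $\sum\mathcal B_N'$ uniformly.

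Since $\Omega_2[V_M]^*=-\Omega_2[V_M]$, taking adjoints only changes a sign and exchanges $\phi$ and $\psi$. The argument below applies to any two annular cutoffs, so we may assume $p\le2$. Grouping the terms of (5.4) by the dyadic ratio $d=N/M\ge\frac1{16}$, we have
$$\sum_N\mathcal B_N'=\sum_dd^{2-2m}S_d,\qquad S_d=\sum_MM^{2-2m}\phi\Big(\frac D{dM}\Big)\Omega_2[V_M]\,\psi\Big(\frac D{dM}\Big).$$
All sums are finite, and $dM\ge2$ in each term.

*Case (b), $m\ge2$.* By Lemma 5.2,
$$\|S_d\|_{1\to1}\lesssim\Big(\sum_M\|M^{2-2m}V_M\|_\sharp^2\Big)^{1/2}\lesssim\|\langle x\rangle V\|_{H^{s_*}}.$$
Since $\sum_dd^{2-2m}<\infty$, this proves the case $p=1$. The remaining $p$ follow by interpolation.

*Case (a).* Put $U_M=M^{s_p}V_M$, so that $\|U_M\|_*\lesssim1$. Consider the analytic family
$$\mathcal T_z(f_M)_M=\sum_MM^{-z}\phi\Big(\frac D{dM}\Big)\Omega_2[U_M]f_M .$$

Let $\operatorname{Re}z=\frac{n-3}2$. For each $y$, apply Lemma 5.2 to the potentials $M^{-z}f_M(y)U_M$, and then integrate in $y$. By (5.1),
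$$\|\mathcal T_z\|_{L^1(\ell^2)\to L^1}\lesssim1 .$$

Let $\operatorname{Re}z=-1$. We have $\|\phi(D/N)\Omega_2[U]\|_{2\to2}\lesssim N^{-1}\|U\|_*$. This follows from Lemma 3.1(a) for input frequencies comparable to $N$, and from (2.7), with $\xi$ and $\eta$ exchanged, for the others. The terms of $\mathcal T_z$ have boundedly overlapping Fourier supports, so
$$\|\mathcal T_z\|_{L^2(\ell^2)\to L^2}\lesssim d^{-1}.$$

Stein interpolation gives $\|\mathcal T_{z_p}\|_{L^p(\ell^2)\to L^p}\lesssim d^{-(1-2\theta)}$, where $z_p=(n-1)\theta-1=s_p+2m-2$. Now $S_df=\mathcal T_{z_p}\big(\psi(D/(dM))f\big)_M$. By the Littlewood–Paley inequality, $\|S_d\|_{p\to p}\lesssim d^{-(1-2\theta)}$. This is summable in $d$ because $\theta<\frac12$. ∎

## 6. Proof of Theorem 1

**Lemma 6.1.** Let $V\in\mathcal C^0$ satisfy (S). For each dyadic $\Lambda\ge1$, the operator $P_{\le\Lambda}\Omega[T_V]P_{\le\Lambda}$ is bounded on $L^p$ for all $1\le p\le\infty$.

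*Proof.* Let $Z$ have Fourier kernel $\Phi(\xi/\Lambda)\Phi(\eta/\Lambda)/(|\xi|^{2m}-|\eta|^{2m}-i0)$. Decompose it dyadically into pieces with $|(\xi,\eta)|\sim r\lesssim\Lambda$, $r\in2^{\mathbb Z}$.

Dividing by $\Pi$, we can write each piece as $b_r\circ\Omega_2[U_r]$, where $\|b_r\|_{\mathcal M}\lesssim r^{2-2m}$ and $\hat U_r=\Phi(\cdot/(4r))$. By scaling, $\|\mathcal L_{U_r}\|_1=Cr^{n-2}$. Since $n>2m$, Lemma 5.1 shows that the pieces are summable on every $L^p$. So $Z$ is bounded on every $L^p$.

Let $\chi=\Phi(\cdot/(2\Lambda))$ and $h(\eta)=\chi(\eta)VR_V(|\eta|)Ve_\eta$. The operator in the lemma is $b\circ Z$, where
$$b(\xi,\eta)=\hat V(\xi-\eta)-\widehat{h(\eta)}(\xi).$$
The first term has $\mathcal M$-norm at most $\|V\|_1$.

For the second, note that $\partial_\eta^\gamma e_\eta\in L^{2,-K-|\gamma|}$. Lemma 2.1 therefore gives
$$\big\|\partial_\eta^\gamma\big(h(\eta)-\chi(\eta)h(0)\big)\big\|_{L^{2,K}}\lesssim|\eta|^{1-|\gamma|}\qquad(|\gamma|\le K).$$
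We use scaling and the Hilbert-space-valued embedding $H^K\subset\mathcal FL^1$. They show that the inverse Fourier transform of the dyadic piece $|\eta|\sim r$ of $h-\chi h(0)$ has $L^1(\mathbb R^n;L^{2,K})$ norm $O(r)$. Summing over $r\lesssim\Lambda$, and using $L^{2,K}\subset L^1$, we get $\|b\|_{\mathcal M}<\infty$. ∎

**Proposition 6.2.** Let $V\in\mathcal C^\alpha$ satisfy (S), let $1\le p\le\infty$, and let $\alpha>s_p-\frac12$. Then $W+\mathcal B$ is bounded on $L^p$.

*Proof.* We remove the output cutoffs by a Neumann series, as with the operator $Q(h)$ in [CCV2]. Comparing the Fourier kernels in (2.6), and using (2.7), we find
$$WP_N=\tilde P_NWP_N-b_N\circ(VWP_N),$$
$$WP_{\le N}=P_{\le4N}WP_{\le N}-b_N'\circ(VWP_{\le N}),$$
where $\|b_N\|_{\mathcal M}+\|b_N'\|_{\mathcal M}\lesssim N^{-2m}$.

For $N\ge N_0$, with $N_0$ large, the maps $X\mapsto b_N\circ(VX)$ and $X\mapsto b_N'\circ(VX)$ are contractions in both the $L^2$ and the $L^p$ operator norms. Both equations can therefore be solved by iteration.

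The second equation and Lemma 6.1 show that $WP_{\le N_0}$ is bounded on $L^p$. In the first equation,
$$\tilde P_NWP_N=P_N-\mathcal B_N-\tilde P_N\Omega[T_V-V]P_N .$$
By (5.6) and Proposition 4.2, this has norm $O(N^{1/2})$ on $L^p$. Hence
$$\|WP_N-P_N+\mathcal B_N\|_{p\to p}\lesssim N^{1/2-2m}+N^{-\varepsilon}\qquad(N>N_0).$$
Sum over $N>N_0$, use (5.6) for the finitely many $\mathcal B_N$ with $N\le N_0$, and apply (5.3). ∎

Theorem 1 follows from Propositions 5.3 and 6.2. For the last sentence of part (b), the condition $\langle x\rangle V\in H^{s_*}$ follows from (2.1) when $\alpha>s_*$. It follows from the Leibniz rule when $\alpha=s_*$ is an integer, that is, when $n$ is odd. ∎

## 7. Proof of Theorem 2

### A necessary condition

For $F$ on $\mathbb R\times S^{n-1}$, let $\hat F(\lambda,\omega)$ be its Fourier transform in the first variable. Define
$$\mathcal A(F,G)=\int_0^\infty(1-\Phi(\lambda))\,\lambda^{n-2m}\iint\hat V(\lambda(\omega'-\omega))\,\hat F(\lambda,\omega)\,\overline{\hat G(\lambda,\omega')}\,d\omega\,d\omega'\,d\lambda .$$
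Recall that, for $|z|\ge1$,
$$\sigma(z):=\int_{S^{n-1}}e^{-iz\cdot\omega}d\omega=\sum_\pm e^{\pm i|z|}a_\pm(|z|).\tag{7.1}$$
Here $a_\pm$ are symbols of order $-\frac{n-1}2$, and $a_\pm(r)=\gamma_\pm r^{-(n-1)/2}(1+O(1/r))$ with $\gamma_\pm\ne0$.

**Lemma 7.1.** Let $V$ be real, bounded and compactly supported. Suppose that $\mathcal B$ is bounded on $L^p$, and let $q=\min(p,p')$. Then $|\mathcal A(F,G)|\lesssim\|F\|_q\|G\|_{q'}$ for all Schwartz functions $F,G$ on $\mathbb R\times S^{n-1}$.

*Proof.* By approximation we may take $F,G\in C_c^\infty$. For large $\ell$, put
$$f_\ell(r\omega)=r^{-(n-1)/2}F(r-\ell,\omega),\qquad g_\ell(r\omega)=r^{-(n-1)/2}G(r-\ell,\omega).$$
Then $\|f_\ell\|_p\|g_\ell\|_{p'}\to\|F\|_p\|G\|_{p'}$ as $\ell\to\infty$. With $\chi_\Lambda(\lambda)=(1-\Phi(\lambda))\Phi(\lambda/\Lambda)$,
$$\langle\mathcal BP_{\le\Lambda}f_\ell,g_\ell\rangle=\int_0^\infty\chi_\Lambda(\lambda)\int V(x)\,\big(E(\lambda)f_\ell\big)(x)\,\big(R(\lambda)\overline{g_\ell}\big)(x)\,dx\,d\lambda .$$

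The kernel of $E(\lambda)$ is $(2\pi)^{-n}\lambda^{n-1}\sigma(\lambda z)$. For bounded $x$ and $t$, we have $|x-(\ell+t)\omega|=\ell+t-x\cdot\omega+O(1/\ell)$. By (7.1) and (2.3), uniformly on $\operatorname{supp}V\times\operatorname{supp}\chi_\Lambda$,
$$E(\lambda)f_\ell(x)=(2\pi)^{-n}\lambda^{\frac{n-1}2}\sum_\pm\gamma_\pm e^{\pm i\lambda\ell}\int\hat F(\mp\lambda,\omega)e^{\mp i\lambda x\cdot\omega}d\omega+O(1/\ell),$$
$$R(\lambda)\overline{g_\ell}(x)=c\,\lambda^{s_*}e^{i\lambda\ell}\int\overline{\hat G(\lambda,\omega')}e^{-i\lambda x\cdot\omega'}d\omega'+O(1/\ell).$$

Let $\ell\to\infty$. The term containing $e^{2i\lambda\ell}$ tends to zero by the Riemann–Lebesgue lemma. Then let $\Lambda\to\infty$. Since $s_*+\frac{n-1}2=n-2m$, the limit is a fixed nonzero multiple of $\mathcal A(F,G)$.

The operators $P_{\le\Lambda}$ are uniformly bounded on $L^p$, so $|\mathcal A(F,G)|\lesssim\|F\|_p\|G\|_{p'}$. Finally, $\mathcal A(F,G)=\overline{\mathcal A(G,F)}$ because $V$ is real, so $p$ and $p'$ may be exchanged. ∎

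### The potential

Take a nonzero $\beta\in C_c^\infty$ with $\beta\ge0$, supported in the ball of radius $1/100$ about $(0,\frac18,0,\dots,0)$. Let $\mathbf e=(1,0,\dots,0)$, and put
$$V(x)=\epsilon\,\beta(x)\sum_{N\ge2}c_N\cos\big(N(|x|-x_1)\big),\qquad c_N=\begin{cases}N^{-\alpha},&\alpha\notin\mathbb Z,\\N^{-\alpha}(\log N)^{-2},&\alpha\in\mathbb Z.\end{cases}$$
The level sets of $|x|-x_1$ are confocal paraboloids, which reflect a plane wave into a spherical wave.

We have $V\in C_c^\alpha$. For integer $\alpha$ the series converges in $C^\alpha$. For noninteger $\alpha$ it is a Weierstrass function composed with a function that is smooth on $\operatorname{supp}\beta$. For small $\epsilon>0$, (2.5) shows that $R(\lambda)V$ has norm less than $1$ on $L^{2,-K-1}$ for all $\lambda\ge0$. So (S) holds.

Set
$$J(\lambda,\omega)=\int\hat V(\lambda(\omega'-\omega))\,d\omega'=\int V(x)e^{i\lambda x\cdot\omega}\sigma(\lambda x)\,dx .$$
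We claim that, for all large dyadic $N$,
$$\operatorname{Re}\big(J(\lambda,\omega)/\gamma_-\big)\gtrsim c_NN^{-(n-1)/2}\qquad\text{if }|\lambda-N|\le1,\ |\omega-\mathbf e|\le1/N.\tag{7.2}$$

To prove this, expand the cosines and use (7.1). Then $J$ is the sum, over dyadic $N'$ and signs $\iota,\iota'$, of the terms
$$\frac{\epsilon c_{N'}}2\int e^{i\Psi}\,\beta(x)\,e^{i(\lambda\omega-N\mathbf e)\cdot x+i\iota'(\lambda-N)|x|}\,a_{\iota'}(\lambda|x|)\,dx,$$
$$\Psi=(\iota N'+\iota'N)|x|+(N-\iota N')x_1 .$$
The amplitudes have bounded derivatives of every order. On $\operatorname{supp}\beta$, the vectors $x/|x|$ and $\mathbf e$ are uniformly independent. Hence $|\nabla\Psi|\gtrsim\max(N,N')$ unless $(N',\iota,\iota')=(N,+,-)$. By nonstationary phase, all the other terms sum to $O(N^{-L})$.

In the remaining term $\Psi=0$. The other phase has absolute value at most $3|x|\le\frac34$, so its cosine exceeds $\frac12$. This proves (7.2).

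Let $h_N\ge0$ be smooth on $S^{n-1}$ and supported in $|\omega-\mathbf e|\le1/N$, with $\int h_N=1$ and $h_N\lesssim N^{n-1}$.

### The case $s_p>\alpha$

Suppose that $W$ is bounded on $L^p$. Interpolating with $L^2$, we may assume $\alpha<s_p<\alpha+\frac12$. By Proposition 6.2, $\mathcal B$ is bounded on $L^p$.

Fix a nonzero $a\in C_c^\infty(-1,1)$, and apply Lemma 7.1 with
$$\hat F=a(\lambda-N)h_N(\omega),\qquad \hat G=a(\lambda-N).$$
Then $\|F\|_q\|G\|_{q'}\lesssim N^{(n-1)/q'}$, while (7.2) gives $|\mathcal A(F,G)|\gtrsim c_NN^{s_*}$. Since $s_*-(n-1)/q'=s_p$, we obtain $c_NN^{s_p}\lesssim1$. This contradicts $s_p>\alpha$.

### The case $n$ even, $\alpha=s_*$, $p\in\{1,\infty\}$

Here $s_*\notin\mathbb Z$, so $c_N=N^{-s_*}$. Suppose that $W$ is bounded on $L^p$. By Proposition 6.2, Lemma 7.1 applies with $q=1$.

For dyadic $\Lambda$, take $\hat F=\Phi(|\lambda|/\Lambda)h_\Lambda(\omega)$, so that $\|F\|_1\lesssim1$. Let $G$ range over Schwartz functions independent of $\omega'$. By duality, the Schwartz function $k_\Lambda$ defined by
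$$\hat k_\Lambda(\lambda)=1_{\lambda>0}\,\chi_\Lambda(\lambda)\,\lambda^{n-2m}\int h_\Lambda(\omega)J(\lambda,\omega)\,d\omega$$
satisfies $\|k_\Lambda\|_{L^1(\mathbb R)}\lesssim1$, uniformly in $\Lambda$.

The $2\pi$-periodization of $k_\Lambda$ has Fourier coefficients $\hat k_\Lambda(l)/2\pi$, and these vanish for $l<0$. Paley's inequality [P] states that the Fourier coefficients at $l=2^j$ of such a function have $\ell^2$ norm bounded by a constant times its $L^1$ norm. Thus
$$\sum_{N\text{ dyadic}}|\hat k_\Lambda(N)|^2\lesssim1 .$$
But (7.2) gives $|\hat k_\Lambda(N)|\gtrsim1$ for all dyadic $N$ between a fixed constant and $\Lambda$. Letting $\Lambda\to\infty$ gives a contradiction. This completes the proof of Theorem 2. ∎

## References

- [A] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).
- [CCV1] F. Cardoso, C. Cuevas, G. Vodev, *Dispersive estimates for the Schrödinger equation in dimensions four and five*, arXiv:0802.1987.
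- [CCV2] F. Cardoso, C. Cuevas, G. Vodev, *High frequency dispersive estimates for the Schrödinger equation in high dimensions*, arXiv, November 2009.
- [CMY] H. Cheng, C. Miao, X. Yao, *Endpoint mapping properties of wave operators for Schrödinger operators in dimensions $n\ge3$*, arXiv:2610.00869.
- [EG1] M. B. Erdoğan, W. R. Green, *Dispersive estimates for the Schrödinger equation for $C^{(n-3)/2}$ potentials in odd dimensions*, Int. Math. Res. Not. (2010).
- [EG2] M. B. Erdoğan, W. R. Green, *The $L^p$-continuity of wave operators for higher order Schrödinger operators*, Adv. Math. (2022), arXiv:2107.09620.
- [EG3] M. B. Erdoğan, W. R. Green, *A note on endpoint $L^p$-continuity of wave operators for classical and higher order Schrödinger operators*, arXiv:2207.14264.
- [EGG] M. B. Erdoğan, M. Goldberg, W. R. Green, *Counterexamples to $L^p$ boundedness of wave operators for classical and higher order Schrödinger operators*, J. Funct. Anal. (2023), arXiv:2206.12929.
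- [FSWY] H. Feng, A. Soffer, Z. Wu, X. Yao, *Decay estimates for higher-order elliptic operators*, Trans. Amer. Math. Soc. 373 (2020).
- [FY] D. Finco, K. Yajima, *The $L^p$ boundedness of wave operators for Schrödinger operators with threshold singularities II. Even dimensional case*, J. Math. Sci. Univ. Tokyo 13 (2006).
- [GV] M. Goldberg, M. Visan, *A counterexample to dispersive estimates for Schrödinger operators in higher dimensions*, Comm. Math. Phys. 266 (2006).
- [JSS] J.-L. Journé, A. Soffer, C. D. Sogge, *Decay estimates for Schrödinger operators*, Comm. Pure Appl. Math. 44 (1991).
- [P] R. E. A. C. Paley, *On the lacunary coefficients of power series*, Ann. of Math. 34 (1933).
- [Y1] K. Yajima, *The $W^{k,p}$-continuity of wave operators for Schrödinger operators*, J. Math. Soc. Japan 47 (1995); Part III (even dimensions), J. Math. Sci. Univ. Tokyo 2 (1995).
- [Y2] K. Yajima, *The $L^p$ boundedness of wave operators for Schrödinger operators with threshold singularities I. The odd dimensional case*, J. Math. Sci. Univ. Tokyo 13 (2006).
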